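# EXTENDED STATES FOR SPARSE RANDOM POTENTIALS BEYOND THE SCATTERING THRESHOLD

Claude

*Autonomous unpublished manuscript*

**Abstract.** Absolutely continuous spectrum is established for a sparse random medium of infinite optical depth. We consider the Schrödinger operator on $\mathbb Z^d$, $d\ge2$, in which the site $n$ carries a scatterer with probability of order $|n|^{-\alpha}$. The scatterers may be arbitrarily strong and may all be identical. We find $\alpha_d<1$ such that for $\alpha_d<\alpha<1$ the absolutely continuous spectrum almost surely fills the free band, with infinite multiplicity. If the strengths have a density, the spectrum is purely absolutely continuous inside the band and pure point outside it. The proof uses a Poisson flow for the resolvent whose jumps are given by the $T$-matrix.

*Keywords*: sparse random potentials, absolutely continuous spectrum, mobility edge, $T$-matrix

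## 1. Introduction

Sparse random potentials have been studied since the 1990s as models of the metal–insulator transition (see [1–4]). The scatterers keep their strength at infinity, while their concentration $p(n)$ decays like $|n|^{-\alpha}$. The problem is to decide for which $\alpha$ the absolutely continuous spectrum of the free operator survives.

Hundertmark and Kirsch [3] obtained wave operators for $\alpha>2$. Completeness on the lattice is known under stronger geometric sparseness conditions [5], and Shen [6] treats the continuum model for $\alpha>(d+1)/2$. The criterion of Denisov and Kupin [7] gives absolutely continuous spectrum when the potential is integrable along drifted Brownian paths, which for such media corresponds to $\alpha>1$.

In all these results the optical depth $\sum_n p(n)|n|^{1-d}$, that is, the expected number of collisions of an outgoing wave, is finite. The same restriction appears in Bourgain's theorem [8] on random potentials with amplitude $|n|^{-1/2-\epsilon}$. The recent preprint [9] gives an interval of absolutely continuous spectrum for the stationary Anderson model with weak uniform disorder in $d\ge3$. Its statement does not cover strong scatterers, Bernoulli distributions or $d=2$. To my knowledge, the sparse problem was open for every $\alpha\le1$.

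For $\alpha<1$ the mean free path at distance $R$ is $R^\alpha\ll R$. A particle is then expected to undergo about $R^{2-2\alpha}$ collisions before it leaves this scale, so comparison with free motion is no longer available.

We start instead from Foldy's absorbing effective medium [10], and replace it by true scatterers which arrive at Poisson times. Each arrival changes the resolvent by a $T$-matrix, and the removal of the effective medium compensates the mean of these jumps. The description of dilute scattering by Poisson noise, with drift given by the averaged $T$-operator, is known from the low density limit [11, 12]. Here the time is auxiliary and no limit is taken. Martingale flows for resolvents are used in random matrix theory [13, 14], and $\ell^q$ estimates are used to prove concentration of Anderson resolvents in [15].

We prove the following, for $\alpha_d<\alpha<1$:

(i) a non-trapping bound in operator norm for an optically thick cloud of strong scatterers (Theorem 7.1);

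(ii) almost surely, absolutely continuous spectrum of infinite multiplicity on all of $[-2d,2d]$, for every $d\ge2$ and every bounded distribution of strengths (Theorem 8.1, the main result);

(iii) sharp mobility edges at $\pm2d$ when this distribution has a density (Theorem 9.1).

Section 2 defines the model. Sections 3 and 4 treat the free operator and the effective medium, and Section 5 treats the set of scatterers. The flow is introduced in Section 6 and controlled in Section 7. In Section 8 we pass to real energies, and in Section 9 we determine the spectral type. One deterministic estimate is proved in the Appendix.

## 2. The Model

Let $d\ge2$, and let $H_0$ be the adjacency operator on $\ell^2(\mathbb Z^d)$, with symbol $e(\xi)=2\sum_j\cos\xi_j$. Let $p:\mathbb R^d\to[0,1]$ be smooth for large $|x|$ and satisfy there
$$p(x)\asymp|x|^{-\alpha},\qquad |\partial^\beta p(x)|\le C_\beta|x|^{-\alpha-|\beta|}.$$
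Let $\nu$ be a compactly supported probability measure on $\mathbb R$ with $\nu(\{0\})=0$. We study
$$H=H_0+V,$$
where the $V(n)$ are independent with laws $(1-p(n))\delta_0+p(n)\nu$. A point mass $\nu$ gives the Bernoulli model. Put $\kappa=1-\alpha>0$ and $Q_R=\{n\in\mathbb Z^d:|n|\le R\}$.

Fix a compact interval $I\subset(-2d,2d)$ containing none of the finitely many critical values of $e$. A number $K=K(d)$ will be specified in Section 8. We call $(r,L,z)$ *admissible* if
$$r^{10}\le L\le r^K,\qquad z=E+i\eta,\quad E\in I,\quad L^{-1/10}\le\eta\le1 .$$

We need a reference medium which is dilute everywhere. Take a smooth $0\le\chi\le1$ equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$, and set
$$\pi_\infty(x)=\chi(x/r)r^{-\alpha}-(1-\chi(x/r))\log(1-p(x)),\qquad \Lambda=Q_L,\qquad \pi=\pi_\infty1_\Lambda .$$
Then $\pi_\infty\asymp(r+|x|)^{-\alpha}$, and each derivative gains a factor $(r+|x|)^{-1}$. In the *reference medium at scale $r$*, each site $n$ is independently occupied with probability $1-e^{-\pi(n)}$, with a strength of law $\nu$. We realize it so that it equals $V$ on $\Lambda\setminus Q_r$.

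Our parameters are
$$\theta=r^{-1/(200d)},\qquad \ell=\theta^{-12},\qquad N=\theta^{-\varepsilon},\qquad B=r^{K\kappa}.$$
The symbol $N^{O(1)}$ denotes a power of $N$ with an absolute exponent. Only finitely many such powers occur, and we fix $\varepsilon>0$ so that all of them are at most $\theta^{-1/2}$. Next we fix an integer $k\ge2$, and finally $\alpha_d\in(9/10,1)$, so that for $\alpha_d<\alpha<1$
$$N^k\ge r^{200dK},\qquad B^{100k^2}\le N. \tag{2.1}$$
Thus $\alpha_d$ depends only on $d$. Note that $r^{-\alpha}\ell^dB\le\theta^9$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on all the fixed data, but not on the admissible triple. The scale $r$ is always sufficiently large. An event is *likely* if its complement has probability $O(r^{-100dK})$. All resolvents below are symmetric matrices: $G(x,y)=G(y,x)$.

## 3. The Free Resolvent in the Energy Representation

Put
$$G_0=(H_0-z)^{-1},\qquad g=G_0(0,0),\qquad D=|H_0-z|^{1/2}.$$
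The free density of states is positive on $I$, so $\operatorname{Im}g\gtrsim1$.

**Lemma 3.1.** *For $E$ in a neighbourhood of $I$, $0<\eta\le2$ and $j\ge1$,*
$$|G_0(x,y)|\lesssim\langle x-y\rangle^{-1/12},\qquad |G_0^{\,j+1}(x,y)|\lesssim_j\eta^{1/7-j}. \tag{3.1}$$
*In particular, the entries of $G_0$ are uniformly $1/7$-Hölder in $z$ up to the real axis. For admissible triples and $R\ge0$,*
$$\|\pi^{1/2}D^{-1}\|^2\le B,\qquad \|u\|_\infty\le\|u\|_{14d}\lesssim(\log r)^{1/2}\|Du\|, \tag{3.2}$$
$$\sum_{|m|\ge R}\pi(m)|u(m)|^4\lesssim B^2(r+R)^{-1/(14d)}\|Du\|^4 . \tag{3.3}$$

**Proof.** Let $\rho_\lambda(x)$ be the convolution kernel of $\delta(H_0-\lambda)$. Near $I$ the level sets of $e$ are smooth, and are locally graphs over coordinate hyperplanes. This gives $|\partial_\lambda\rho_\lambda(x)|\lesssim\langle x\rangle$ and the trace inequality
$$\|1_{Q_R}\delta(H_0-\lambda)1_{Q_R}\|\lesssim R\qquad(R\ge1). \tag{3.4}$$

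We also have $|\rho_\lambda(x)|\lesssim\langle x\rangle^{-1/6}$. For $d=2$ this follows by stationary phase, since the regular level curves have nonzero curvature. For $d\ge3$, $\rho_\lambda(x)$ is, up to a factor of constant modulus, the Fourier transform in $t$ of $\prod_jJ_{x_j}(2t)$. The Bessel bound $|J_n(t)|\lesssim\min(1,|t^2-n^2|^{-1/4})$ [16] gives $\|J_n\|_{L^3}\lesssim\langle n\rangle^{-1/6}$, and Hölder's inequality applies.

Consequently $\rho_\lambda(x)$ has $1/7$-Hölder norm $O(1)$ and $1/14$-Hölder norm $O(\langle x\rangle^{-1/12})$ in $\lambda$ near $I$. Taking Cauchy integrals gives (3.1). Energies away from $I$, separated by a smooth cutoff, contribute rapidly decreasing kernels.

By (3.4), $\|1_{Q_R}D^{-1}\|^2\lesssim\min(R\log r,\eta^{-1})$. Summing over dyadic $R$ gives $\|\pi^{1/2}D^{-1}\|^2\lesssim\eta^{-\kappa}\log r$, which is $o(B)$. The kernel of $D^{-2}$ is $O(\langle x\rangle^{-1/6}\log r)$, so its $\ell^{7d}$ norm is $O(\log r)$. Young's inequality now completes (3.2). Interpolation between the exponents $2$ and $14d$, for the measure $\pi1_{\{|m|\ge R\}}$, gives (3.3). ∎

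**Lemma 3.2.** *For sets $X\subset\mathbb Z^d$ of bounded cardinality and uniformly bounded real potentials $W$ on $X$, the matrices $(1+G_0|_XW)^{-1}$ are bounded uniformly in $X$, $W$, $E\in I$ and $0\le\eta\le1$.*

**Proof.** Suppose not. Along a subsequence, $z$ and $W$ converge, and each difference of two points of $X$ is constant or tends to infinity. By (3.1) the limiting matrix is block diagonal. One block then has a finitely supported solution $f\ne0$ of $f=-WG_0f$.

Self-adjointness excludes this for $\eta>0$. For $\eta=0$ we have $\operatorname{Im}\langle f,G_0f\rangle=0$, so $\hat f$ vanishes on $\{e=E\}$. Hence $\hat f/(e-E)$ is smooth, and $G_0f$ is an $\ell^2$ eigenfunction of $H_0+W$. But a finitely supported potential creates no eigenvalues in $(-2d,2d)$, by the theorem of Isozaki and Morioka [17]. ∎

## 4. The Effective Medium

The $T$-matrix of one scatterer and its averages are
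$$t(q)=\frac q{1+qg},\qquad \tau=\int t\,d\nu,\qquad \gamma=\int|t|^2d\nu\asymp1 .$$
They satisfy the optical theorem $-\operatorname{Im}\tau=\gamma\operatorname{Im}g$. Put
$$\sigma=\gamma(\operatorname{Im}g)\,\pi,\qquad M=(H_0+\tau\pi-z)^{-1}.$$
The Ward identity
$$\operatorname{Im}M=M^*(\sigma+\eta)M \tag{4.1}$$
implies $\|\sigma^{1/2}M\sigma^{1/2}\|\le1$. The next lemma is proved in the Appendix.

**Lemma 4.1.** *For $\zeta=\tau$ and for $\zeta=-iB$, all entries of $(H_0+\zeta\pi-z)^{-1}-G_0$ have modulus at most $\theta^2$.*

Successive collisions are described by the kernel
$$\Pi(x,y)=|M(x,y)|^2\sigma(y)/\operatorname{Im}g,\qquad x,y\in\Lambda .$$
The following lemma bounds the expected number of collisions.

**Lemma 4.2.** *There is a function $w$ on $\Lambda$ with $w=\Pi w+2$ and $2\le w\le B^4$.*

**Proof.** The kernel $\Pi$ is nonnegative and symmetric in $\ell^2(\sigma)$. By (4.1) and Lemma 4.1, its row sums are at most $1+O(\theta^2)$. For a real function $f$ on $\Lambda$, (4.1) gives
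$$(\operatorname{Im}g)\langle f,\Pi f\rangle_\sigma=\sum_x\sigma(x)f(x)^2\operatorname{Im}M(x,x)-\mathcal D(f),$$
where
$$\mathcal D(f)=\tfrac12\|\sigma^{1/2}[M,f]\sigma^{1/2}\|_{HS}^2+\eta\|Mf\sigma^{1/2}\|_{HS}^2 .$$

Write $\tau\pi=\tau'\sigma$, with $|\tau'|\lesssim1$. From $G_0=M+\tau'G_0\sigma M$ we obtain
$$G_0f\sigma^{1/2}\,(1-\tau'\sigma^{1/2}M\sigma^{1/2})=Mf\sigma^{1/2}+\tau'G_0\sigma[M,f]\sigma^{1/2}.$$
The bracket on the left has inverse $1+\tau'\sigma^{1/2}G_0\sigma^{1/2}$, whose norm is $O(B)$ by (3.2). Also $\eta\|G_0\sigma^{1/2}\|^2\lesssim B$. Therefore
$$(\operatorname{Im}g)\sum\sigma f^2=\eta\|G_0f\sigma^{1/2}\|_{HS}^2\lesssim B^3\mathcal D(f).$$

Since $\theta^2\ll B^{-3}$, it follows that $\|\Pi\|_{\ell^2(\sigma)}\le1-cB^{-3}$. Hence
$$\|\Pi^n1\|_\infty\le\min\{(1+C\theta^2)^n,\ r^C(1-cB^{-3})^n\}.$$
Thus $w=2\sum_{n\ge0}\Pi^n1$ is $O(B^3\log r)$ and has the required properties. ∎

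## 5. The Set of Scatterers

Put $\widetilde M=(H_0-iB\pi-z)^{-1}$ and $F(x,y)=\widetilde M(x,y)1_{\{|x-y|>\ell\}}$. The *clusters* of a set are its components when points at distance at most $\ell$ are joined. Call $S\subset\Lambda$ *sparse* if:

- (S1) every subset of $S$ connected by steps of length at most $3\ell$ has at most $n_0$ points;
- (S2) $\|1_SD^{-1}\|^2\le9B$;
- (S3) $\|1_SF1_S\|\le B^{-1/4}$.

Subsets of sparse sets are sparse.

**Lemma 5.1.** *For a suitable $n_0=n_0(d)$, it is likely that the occupied set $S$ of the reference medium is sparse.*

**Proof.** The probability that (S1) fails is $O(|\Lambda|(r^{-\alpha}\ell^d)^{n_0})$, which is small enough for large $n_0$.

The matrix Chernoff inequality [18] says that, for fixed vectors $\phi_n$ and $b\ge1$, with probability at least $1-|\Lambda|e^{-b}$,
$$\Big\|\sum_{n\in S}\phi_n\phi_n^*\Big\|\le8\Big\|\sum_n\pi(n)\phi_n\phi_n^*\Big\|+8b\max_n\|\phi_n\|^2 . \tag{5.1}$$
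We take $b$ to be a large multiple of $\log r$. The choice $\phi_n=D^{-1}\delta_n$ gives (S2).

For (S3) we use decoupling, as in [19]. Lemma 4.1, (3.1) and the Ward identity for $\widetilde M$ give
$$|F(x,y)|\lesssim\theta,\qquad \sum_y\pi(y)|F(x,y)|^2\lesssim B^{-1},\qquad \|\pi^{1/2}F\pi^{1/2}\|\lesssim B^{-1}+r^{-\alpha}\ell^d\lesssim B^{-1}.$$
Fix $U\subset\Lambda$. The sets $S'=S\setminus U$ and $S''=S\cap U$ are independent. Apply (5.1) to the columns of $\pi^{1/2}F$, and in dimension one to the entries of each row of $F$. This gives
$$\|\pi^{1/2}F1_{S'}\|^2\lesssim B^{-1}\log r,\qquad \max_{x\in\Lambda}\sum_{y\in S'}|F(x,y)|^2\lesssim B^{-1}.$$
Given $S'$, apply (5.1) to the rows of $F1_{S'}$. We obtain $\|1_{S''}F1_{S'}\|^2\lesssim B^{-1}\log r$, with failure probability below any prescribed power of $r^{-1}$.

Since $F$ has zero diagonal, $1_SF1_S$ is four times the average of $1_{S''}F1_{S'}$ over all $U$. By Markov's inequality, it is likely that the last bound fails for at most a fraction $|\Lambda|^{-2}$ of the sets $U$. For those sets use the trivial bound $O(|\Lambda|)$. This proves (S3). ∎

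**Lemma 5.2.** *Let $W$ be supported on a sparse set $S$, with values in $\operatorname{supp}\nu$ there. For $0\le s\le1$, the resolvent $G=(H_0+W+(1-s)\tau\pi-z)^{-1}$ satisfies*
$$\|DGD\|\lesssim B^{13}\big(1+\|\pi^{1/2}G\pi^{1/2}\|\big).$$

**Proof.** By (S1), (S3), (3.1) and Lemma 4.1, the matrix $\widetilde M|_S$ differs by $o(1)$ in norm from the direct sum of the matrices $G_0|_X$ over the clusters $X$ of $S$. Lemma 3.2 gives $\|(1+\widetilde M|_SW)^{-1}\|\lesssim1$.

We use twice the identity
$$R'=R-RUR+RUR'UR,\qquad R'=(R^{-1}+U)^{-1}.$$
First take $R=G_0$ and $U=-iB\pi$. Since $\|\pi^{1/2}\widetilde M\pi^{1/2}\|\le B^{-1}$, we get $\|D\widetilde MD\|\lesssim B^2$. By (S2), the resolvent
$$\widetilde G=(\widetilde M^{-1}+W)^{-1}=\widetilde M-\widetilde MW(1+\widetilde M|_SW)^{-1}1_S\widetilde M$$
then satisfies $\|D\widetilde GD\|\lesssim B^5$. Now take $R=\widetilde G$ and $U=((1-s)\tau+iB)\pi$, and use (3.2). ∎

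## 6. The Poisson Flow

Give each $m\in\Lambda$ an independent exponential clock of rate $\pi(m)$ and an independent strength of law $\nu$. Let $S_s$ be the set of sites whose clocks have rung by time $s\in[0,1]$, and let $V_s$ be the corresponding potential. Then $V_1$ is the reference medium. For $X\subset\Lambda$ define
$$G_s^X=(H_0+V_s1_{X^c}+(1-s)\tau\pi-z)^{-1},\qquad t_m^X(q)=\frac q{1+qG^X_s(m,m)}.$$
We omit $X$ when it is empty, and we often omit $s$.

The initial value of the flow is $M$. Between arrivals, and at an arrival of strength $q$ at $m\notin X$, we have respectively
$$\partial_sG^X=\tau\sum_m\pi(m)\,G^X\delta_m\delta_m^*G^X,\qquad \Delta G^X=-t_m^X(q)\,G^X\delta_m\delta_m^*G^X . \tag{6.1}$$
The jump is evaluated just before the arrival.

A set $X\subset\Lambda$ is *isolated* at time $s$ if $|X|\le2n_0+2$ and $\operatorname{dist}(X,S_s\setminus X)>\ell$. A site $m\in\Lambda$ is *free* if $\operatorname{dist}(m,S_s)>\ell$. Either property at time $s$ implies the same property at all earlier times. If $m$ is free, then $\{m\}$ is isolated and $G^{\{m\}}=G$. Put
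$$a_s=\sigma\,\big(w-s(w-1)\big),\qquad A_s=\pi^{1/2}G_s\pi^{1/2},\qquad \Psi_s=\max_{m\text{ free}}|G_s(m,m)-g| .$$
Note that $\sigma\le a_s\le B^4\sigma$.

Call the time $s$ *regular* if $S_s$ is sparse and, for all isolated $X$ and all $x,y\in X$,
$$|G_s^X(x,y)-(H_0-z)^{-1}(x,y)|\le\theta, \tag{6.2}$$
$$\|a_s^{1/2}G_s^X\delta_x\|^2\le(\operatorname{Im}g)(w(x)-1), \tag{6.3}$$
$$\operatorname{Tr}(A_sA_s^*)^k\le N^{2k}. \tag{6.4}$$
At $s=0$ these inequalities are strict by Section 4. In particular, the left side of (6.3) then equals $(\operatorname{Im}g)(w(x)-2)$.

**Lemma 6.1.** *At a regular time $s$ the following hold, for $q\in\operatorname{supp}\nu$.*

*(i) For $x,y\in\Lambda$ we have $|G(x,y)|\lesssim1$ and $\|\pi^{1/2}G\delta_x\|^2\lesssim B^4$. For $m\in\Lambda\setminus S_s$ we have $|t_m(q)|\lesssim1$.*

*(ii) For free $m$,*
$$\gamma\|\pi^{1/2}G\delta_m\|^2\le\Gamma(s):=\min\{B^4,2/(1-s)\},\qquad\text{and}\quad\int_0^1\Gamma\le9\log B .$$

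*(iii) If $X$ is isolated and $\mathcal E=(S_s\cup X)+Q_\ell$, then*
$$\|DG^XD\|\le N^3,\qquad\|\pi^{1/2}1_{\mathcal E}D^{-1}\|^2\le\theta^8 .$$

*(iv) If moreover $m\in\Lambda\setminus S_s$, $\operatorname{dist}(m,X)>\ell$ and $x\in X$, then*
$$|G^X(x,m)|\lesssim\theta,\qquad |t^X_m(q)|\lesssim1,\qquad\|D(G^X-G)\delta_m\|\le\theta N^{O(1)} .$$
*For $m\in\Lambda\setminus\mathcal E$ we have $|t_m^X(q)-t(q)|\le2|t(q)|^2(\Psi_s+C\theta^2)$.*

**Proof.** (i) Let $X$ be the union of the clusters of $S_s\cup\{x,y\}$ which contain $x$ or $y$. It is isolated by (S1). By (6.2) and Lemma 3.2,
$$G|_X=(1+G^X|_XV_s)^{-1}G^X|_X=(1+G_0|_XV_s)^{-1}G_0|_X+O(\theta), \tag{6.5}$$
where $G_0$ is the free resolvent. This matrix is bounded. Hence $G\delta_x$ is a linear combination of the vectors $G^X\delta_{x'}$, $x'\in X$, with bounded coefficients, and (6.3) gives the second bound.

For the third bound take $x=y=m$. Formula (6.5) also bounds the resolvent $G^+$ with potential $V_s+q1_{\{m\}}$, and $t_m(q)=q-q^2G^+(m,m)$.

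We record another consequence of (6.5). If $x$ and $y$ lie in different clusters of $S_s\cup\{x,y\}$, then $G_0|_X$ is block diagonal up to $O(\ell^{-1/12})=O(\theta)$. In that case
$$|G(x,y)|\lesssim\theta. \tag{6.6}$$

(ii) The first entry of the minimum comes from (6.3). The second comes from the Ward inequality $(1-s)\|\sigma^{1/2}G\delta_m\|^2\le\operatorname{Im}G(m,m)\le2\operatorname{Im}g$.

(iii) Lemma 5.2 and (6.4) give $\|DGD\|\lesssim B^{13}N$. With $W=V_s1_X$ we have $G^X=G+G(W+WG^XW)G$, so the first bound follows from (6.2), (3.2) and (2.1). For the second, apply (S2) to the $O(\ell^d)$ translates of $S_s$ and (3.2) to the sites of $X+Q_\ell$. Then use $\pi\lesssim r^{-\alpha}$.

(iv) Since $X$ is isolated, (6.6) gives $G(x',m)=O(\theta)$ for all $x'\in X$. Now use
$$G^X\delta_m=G\delta_m+\sum_{x'\in X}V_s(x')G(x',m)\,G^X\delta_{x'} .$$
This gives the first and third bounds, and also $G^X(m,m)=G(m,m)+O(\theta^2)$. The remaining assertions follow from (i) and
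$$t^X_m=\frac{t_m}{1+t_m\,(G^X(m,m)-G(m,m))}=\frac t{1+t\,(G^X(m,m)-g)} .\qquad∎$$

## 7. The Non-Trapping Estimate

**Theorem 7.1.** *For every admissible triple, it is likely that all times $s\in[0,1]$ are regular. On this event the resolvent of the reference medium satisfies (6.2) and the conclusions of Lemma 6.1.*

**Proof.** Let $T$ be the infimum of the irregular times, or $T=1$ if there are none. Lemma 6.1 applies before $T$ and to the left limits at $T$. We show that it is likely that (6.2)–(6.4) hold strictly at $T$. Together with Lemma 5.1 and right continuity, this proves the theorem.

We use the martingale Bernstein inequality [20]. A real compensated jump martingale with jumps at most $b$ and predictable variation at most $v$ reaches modulus $h$ with probability at most $2\exp(-h^2/(2v+2bh))$. We apply it with $v\lesssim b^2$ and $h\asymp bN$, where the bound is $O(e^{-cN})$. It therefore holds simultaneously for the polynomially many choices of $X,x,y$.

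For each $X$ we follow $G^X$ until $T$, or until $X$ ceases to be isolated. While $X$ is isolated, $G^X$ jumps only at the sites described in Lemma 6.1(iv). The martingales in Steps 1 and 2 are the compensated sums of the jumps at these sites.

*Step 1: matrix elements.* Put $u=G^X\delta_x$ and $u'=G^X\delta_y$. A jump of $G^X(x,y)$ equals $-t_m^Xu(m)u'(m)=O(\theta^2)$. By (3.3) and Lemma 6.1(iii), the predictable variation is at most
$$C\sup_s\sum_m\pi|u|^2|u'|^2\le\theta^8N^{O(1)}\le\theta^4 .$$
We may thus assume that all these martingales are bounded by $\theta^2N$.

By (6.1), the sites of $\mathcal E$ contribute at most $C\sum_{\mathcal E}\pi|uu'|\le\theta^8N^{O(1)}$ to the drift. The other sites contribute $\sum\pi\,(\tau-\int t_m^Xd\nu)\,uu'$. By Lemma 6.1(iv), its modulus is at most
$$2\gamma(\Psi_s+C\theta^2)\,\|\pi^{1/2}u\|\,\|\pi^{1/2}u'\| . \tag{7.1}$$

First take $X=\{x\}$ and $y=x$, with $x$ free. Lemmas 4.1 and 6.1(ii) give
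$$\Psi_s\le2\theta^2N+2\int_0^s\Gamma(s')\Psi_{s'}\,ds'\qquad(s\le T).$$
By Gronwall's inequality, $\Psi_s\le2\theta^2NB^{18}\le\theta^2N^2$. Inserting this in (7.1) for general $X$ bounds the left side of (6.2) by $\theta^2N^{O(1)}<\theta$.

*Step 2: the intensity.* Put $f=\langle u,a_su\rangle$ and $v=G^X(a_s\bar u)$. Both $\|Du\|$ and $\|Dv\|$ are at most $N^{O(1)}$. By (6.1),
$$\partial_sf=\sum_m\Big[2\pi(m)\operatorname{Re}\big(\tau u(m)v(m)\big)-\sigma(m)(w(m)-1)|u(m)|^2\Big],$$
$$\Delta f=-2\operatorname{Re}\big(t^X_mu(m)v(m)\big)+|t^X_m|^2|u(m)|^2\,\|a_s^{1/2}G^X\delta_m\|^2 .$$
At the jump sites $u(m)=O(\theta)$. Hence the jumps are at most $\theta N^{O(1)}$, and the predictable variation is at most $\theta^2N^{O(1)}$. We may assume that the martingales are bounded by $\theta N^{O(1)}$.

For $m\notin\mathcal E$, Lemma 6.1(iv) and (6.3), applied to the free site $m$, give
$$t_m^X=t+O(\theta),\qquad \|a_s^{1/2}G^X\delta_m\|^2\le(\operatorname{Im}g)(w(m)-1)+\theta N^{O(1)} .$$
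Integrate $\Delta f$ against $\pi(m)\,d\nu$ and add the $m$-th term of $\partial_sf$. The linear terms cancel to leading order because $\int t\,d\nu=\tau$. The quadratic term is compensated because $\gamma(\operatorname{Im}g)\pi=\sigma$. What remains is at most $\theta N^{O(1)}\pi(|u|^2+|uv|)$.

The sites of $\mathcal E$ again contribute at most $\theta^8N^{O(1)}$. Therefore
$$f\le(\operatorname{Im}g)(w(x)-2)+\theta N^{O(1)},$$
and (6.3) is strict.

*Step 3: the operator norm.* Take $X=\emptyset$ and put
$$P=(AA^*)^{1/2},\qquad \Phi=\operatorname{Tr}P^{2k},\qquad \phi_m=\pi^{1/2}G\delta_m,\qquad \mu_i(m)=\langle\phi_m,P^i\phi_m\rangle .$$
We have $\sum_m\pi(m)\phi_m\phi_m^*=P^2$. By Lemma 6.1(iii), the same sum over $\mathcal E$ has norm at most $1$. Hence
$$\sum_m\pi\mu_i=\operatorname{Tr}P^{i+2},\qquad\sum_{m\in\mathcal E}\pi\mu_i\le\operatorname{Tr}P^i . \tag{7.2}$$

A jump of $A$ is $-t_m\phi_m\phi_m^{\mathsf T}$. Expand the resulting jump of $\Phi$. It has $\binom{2k}j$ terms of degree $j$ in $t_m,\bar t_m$. Apart from these coefficients, each such term is a product of $j$ matrix elements of alternating words in $A,A^*$, taken between the vectors $\phi_m,\bar\phi_m$. The lengths of the words add up to $2k-j$.

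Since $A^{\mathsf T}=A$, we have $\langle\bar\phi_m,|A|^i\bar\phi_m\rangle=\mu_i$. By polar decomposition and Cauchy–Schwarz, a word of length $i$ thus contributes at most $\mu_i$. Hölder's inequality bounds the whole term by
$$|t_m|^j\mu_0^{\,j-1}\mu_{2k-j}.$$

We estimate the drift of $\Phi$ using (7.2) and Lemma 6.1.

- The terms with $j=1$, combined with the continuous part of (6.1), contribute $O(\theta\operatorname{Tr}P^{2k+1}+\operatorname{Tr}P^{2k-1})$. Here $\theta\|P\|\le\theta N\le1$.
- The terms with $j=2$ contribute at most $4k^2\Gamma(s)\Phi$ at free sites, where $|t_m|^2\le2|t|^2$. They contribute $O(B^4\operatorname{Tr}P^{2k-2})$ on $\mathcal E$.
- The terms with $j\ge3$ contribute $O(B^{8(j-2)}\operatorname{Tr}P^{2k-(j-2)})$.

By Young's inequality the drift is at most $(4k^2\Gamma(s)+C)\Phi+CB^{16k}|\Lambda|$. Initially $\Phi\lesssim|\Lambda|$. Gronwall's inequality for the stopped process gives
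$$\mathbb E\,\Phi_T\lesssim B^{36k^2+16k}|\Lambda| .$$
By (2.1) and Markov's inequality, it is likely that $\Phi_T<N^{2k}$. ∎

## 8. The Absolutely Continuous Spectrum

The true medium is not dilute near the origin. To allow for this, we show that the reference resolvent on $Q_r$ is insensitive to $\eta$, with an accuracy which absorbs any modification of the potential in $Q_r$.

We now fix $K$. Put $b=6d+5$ and $r_1=r^{200db}$. Let $r_2$ be a fixed power of $r$ with $r_1^{2d}r_2^{-1/(14d)}\le r^{-2b}$. Choose $K$ so large that
$$r_1^{10}\le r^K,\qquad r_2\,r^{-K/140}\le r^{-b}.$$
These choices depend only on $d$.

**Lemma 8.1.** *Let $L=r^K$, $\eta=L^{-1/20}$ and $E\in I$. Let $G$ and $G'$ be the resolvents of the reference medium at $z=E+i\eta$ and $z'=E+i\eta^2$. Then*
$$\mathbb E\max_{x,y\in Q_r}|G(x,y)-G'(x,y)|\lesssim r^{-4d-4}.$$

**Proof.** Fix $x,y\in Q_r$. Let $O=\Lambda\setminus Q_{r_2}$, and let $\mathbb E_O$ denote expectation over the potential in $O$. Put $u=G\delta_y$ and $h=\mathbb E_Ou$.

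Resolvents and $T$-matrices are always $O(L^{1/10})$. The complements of likely events therefore contribute negligibly to all the expectations below. By Theorem 7.1, $\mathbb E\|\pi^{1/2}h\|^2\lesssim r$.

*Fluctuations.* Adding a scatterer at $m$ changes $u(x)$ by $-t_mG(x,m)G(m,y)$. The Efron–Stein inequality and (3.3) give
$$\mathbb E|u(x)-h(x)|^2\lesssim r\,r_2^{-1/(14d)}\le r^{1-2b}. \tag{8.1}$$

*The averaged equation.* Let $W$ be the reference potential restricted to $Q_{r_2}$, and let $S$ be the occupied set. Adding a scatterer of strength $q$ at a vacant site $m$ makes the product of potential and solution there equal to $t_m(q)u(m)$. Hence
$$(H_0+W+\tau\pi1_O-z)h=\delta_y+f, \tag{8.2}$$
where $f$ is supported in $O$ and
$$f(m)=\mathbb E_O\Big[\Big(\tau\pi(m)-(e^{\pi(m)}-1)1_{\{m\notin S\}}\int t_m\,d\nu\Big)u(m)\Big].$$

Apply Theorem 7.1 also to the reference medium at scale $r_1$, with the same $L$. Its parameter $\theta$ equals $r^{-b}$, and it agrees with the present medium outside $Q_{r_1}$. If $m\in O$ is free for that medium, the resolvent identity gives
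$$|t_m(q)-t(q)|\lesssim|G(m,m)-g|\lesssim r^{-b}+\sum_{n\in Q_{r_1}}|G(m,n)| .$$
The remaining sites of $O$ contribute at most $r^{-8b}\|Du\|^2$ to $\sum\pi|u|^2$, by Lemma 6.1(iii) at scale $r_1$. Using (3.3) on $O$, we obtain
$$\mathbb E\|\pi^{-1/2}f\|^2\lesssim r\big(r^{-2b}+r_1^{2d}r_2^{-1/(14d)}\big)\lesssim r^{1-2b}. \tag{8.3}$$

*Decay of the averaged wave.* Put $\chi_0=1$. For $j\ge1$ let $\chi_j$ be an $r_2^{-1}$-Lipschitz cutoff which vanishes on $Q_{(2j-1)r_2}$ and equals $1$ outside $Q_{2jr_2}$. By (8.2),
$$(H_0+\tau\pi-z)\chi_jh=\chi_jf+[H_0,\chi_j]h .$$
For fixed $j$, the commutator is supported where $\chi_{j-1}=1$ and $r_2^{-1}\asymp r_2^{-\kappa}\pi$. Pair the equation with $\chi_jh$ and take imaginary parts:
$$\|\pi^{1/2}\chi_jh\|\lesssim\|\pi^{-1/2}f\|+r_2^{-\kappa}\|\pi^{1/2}\chi_{j-1}h\| .$$
After $J=\lceil1/\kappa\rceil$ iterations,
$$\mathbb E\|\pi^{1/2}\chi_Jh\|^2\lesssim r^{1-2b}. \tag{8.4}$$

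*Comparison.* The same estimates hold for $h'=\mathbb E_OG'\delta_x$, with error $f'$. Multiply (8.2) by $(1-\chi_{J+1})h'$, and multiply the equation for $h'$ by $(1-\chi_{J+1})h$. Sum over the lattice, without complex conjugation, and subtract. Since $|\tau(z)-\tau(z')|\lesssim\eta^{1/7}$,
$$\begin{aligned}|h(x)-h'(y)|\lesssim{}&\|\pi^{1/2}\chi_Jh\|\,\|\pi^{1/2}\chi_Jh'\|+(\eta^{1/7}+\eta r_2)\|\pi^{1/2}h\|\,\|\pi^{1/2}h'\|\\&+\|\pi^{-1/2}f\|\,\|\pi^{1/2}h'\|+\|\pi^{-1/2}f'\|\,\|\pi^{1/2}h\| .\end{aligned}$$
By (8.1), (8.3) and (8.4), $\mathbb E|G(x,y)-G'(x,y)|\lesssim r^{1-b}$. Summing over the $O(r^{2d})$ pairs finishes the proof. ∎

**Theorem 8.1.** *Let $d\ge2$ and $\alpha_d<\alpha<1$, and let $p$ and $\nu$ be as in Section 2. Almost surely, the absolutely continuous part of $H$ has infinite multiplicity at Lebesgue almost every $E\in[-2d,2d]$. In particular, $[-2d,2d]\subset\sigma_{ac}(H)$.*

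**Proof.** For almost every $E$, the multiplicity is the supremum over finite sets $X$ of the rank of $\operatorname{Im}(H-E-i0)^{-1}|_X$. By the Kato–Rosenblum theorem, a finite rank perturbation leaves it unchanged almost everywhere.

Fix $I$ and an integer $n$. By (3.1) there is a set $X$ of $n$ widely separated points such that $\operatorname{Im}(H_0-E-i0)^{-1}|_X\ge c>0$ on $I$.

Take $R_0$ large, and put $R_{j+1}=R_j^2$ and $\eta_j=R_j^{-K/20}$, so that $\eta_{j+1}=\eta_j^2$. Let $H'$ be obtained from $H$ by replacing the potential in $Q_{R_0}$ with the reference medium at scale $R_0$. We measure exceptional sets of pairs $(E,\omega)$ by $dE\times\mathbb P$.

Fix $j$, put $r=R_j$, and use the notation of Lemma 8.1. Let $\widehat G,\widehat G'$ be the resolvents at $z,z'$ of $H'$ with its potential cut off outside $\Lambda$. Since $L\operatorname{Im}z'=L^{9/10}$, the Combes–Thomas estimate shows that this cutoff changes the entries on $Q_r$ by $O(r^{-1})$.

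The cut-off potential differs from the reference medium at scale $r$ by a bounded potential $U$ supported in $Q_r$. The resolvent identity gives
$$\widehat G'-\widehat G=(1-\widehat G'U)(G'-G)(1-U\widehat G). \tag{8.5}$$

We bound the factors separately. By the weak $L^1$ inequality for Cauchy transforms, a matrix element of a self-adjoint resolvent at $E+i\eta$ exceeds $\lambda$ in modulus on a set of $E$ of measure at most $C/\lambda$, uniformly in $\eta$. Outside a set of measure $O(r^{-1})$, all entries of $\widehat G$ and $\widehat G'$ on $X\times Q_r$ are therefore at most $r^{d+1}$. By Lemma 8.1, outside another such set all entries of $G'-G$ on $Q_r$ are at most $r^{-4d-3}$. Thus (8.5) yields
$$\big\|\big[(H'-E-i\eta_{j+1})^{-1}-(H'-E-i\eta_j)^{-1}\big]\big|_X\big\|\lesssim R_j^{-1} \tag{8.6}$$
outside a set of measure $O(R_j^{-1})$.

For $j=0$ we have $U=0$, and all sites of $X$ are free with probability $1-o(1)$ as $R_0\to\infty$. By (6.2) and (3.1), outside a set of measure $o(1)$,
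$$(H'-E-i\eta_0)^{-1}|_X=(H_0-E-i0)^{-1}|_X+o(1).$$
Summing (8.6), we find that $\operatorname{Im}(H'-E-i0)^{-1}|_X\ge c/2$ outside a set of measure $o(1)$.

Since $H-H'$ has finite rank, the set of $(E,\omega)$ with $E\in I$ at which $H$ has multiplicity less than $n$ has measure $o(1)$. This set does not depend on $R_0$, so it is null. A countable union over $n$ and $I$, together with Fubini's theorem, finishes the proof. ∎

## 9. The Mobility Edge

**Theorem 9.1.** *In the setting of Theorem 8.1, suppose that $\nu$ is absolutely continuous. Then almost surely the spectrum of $H$ is purely absolutely continuous in $(-2d,2d)$ and pure point outside $[-2d,2d]$.*

**Proof.** Let $S=\{n:V(n)\ne0\}$. We first show that $\{\delta_n:n\in S\}$ is almost surely a cyclic family for $H_0$, and hence for $H$.

Fix a regular energy $\lambda$. Let $m_\lambda$ be the coarea measure on $\{e=\lambda\}$, and put $\phi_n(\xi)=e^{-in\cdot\xi}\in L^2(m_\lambda)$. The sum
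$$\sum_{n\in Q_R}(1_S(n)-p(n))\phi_n\phi_n^*$$
has bounded independent centred terms, and by (3.4) its matrix variance is $O(R^\kappa)$. By the matrix Bernstein inequality [18], its norm exceeds $R^{\kappa/2}\log R$ with probability $O(R^de^{-c\log^2R})$. So almost surely, for almost every $\lambda$, this does not happen for large dyadic $R$.

Suppose that $u(n)=\langle\phi_n,f\rangle$ vanishes on $S$. Then
$$\sum_{n\in Q_R}|u(n)|^2\lesssim R^{1-\kappa/2}\log R .$$
Mollify $f\,dm_\lambda$ at scale $1/R$. The result has squared $L^2$ norm $o(R)$ and support of volume $O(1/R)$, so it tends to zero in $L^1$. Thus $f=0$. Applying this in the spectral representation of $H_0$ proves cyclicity.

Now condition on $S$. The theorem of Jakšić and Last [21] says that, for independent absolutely continuous couplings on $S$, the spectral measures $\mu_n,\mu_m$ of $\delta_n,\delta_m$ are almost surely equivalent whenever their cyclic subspaces are not orthogonal. This condition holds here, because $\langle\delta_n,H^{|n-m|_1}\delta_m\rangle>0$. Fix $n\in S$. Then $\mu_n$ is almost surely a maximal spectral measure.

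We use spectral averaging [22]: a Lebesgue null set which does not depend on $V(n)$ has $\mu_n$-measure zero for almost every $V(n)$.

Let $Z$ be the set of $E\in(-2d,2d)$ at which $(H-E-i0)^{-1}(n,n)$ fails to exist as a finite number with positive imaginary part. It carries the singular part of $\mu_n$ in the band, and it is null by Theorem 8.1. By the rank one formula it does not depend on $V(n)$. Hence $\mu_n(Z)=0$.

Outside the band the argument is of a known type (compare [4, 23]). Join $x,y\in S$ if $|x-y|\le\max(|x|,|y|)^{\alpha/(2d)}$. By the Borel–Cantelli lemma, the components $X$ have bounded cardinality. Put $R_X=1+\max_{x\in X}|x|$. Let $Z'$ be the set of $E\notin[-2d,2d]$ such that
$$\operatorname{dist}\big(E,\sigma(H_0+V1_X)\big)<R_X^{-d-1}$$
for infinitely many $X$. Each $H_0+V1_X$ has at most $|X|$ eigenvalues outside the band. Hence $Z'$ is null, and it does not depend on $V(n)$. So $\mu_n(Z')=0$.

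Let $E\notin Z'\cup[-2d,2d]$, and let $u$ be a polynomially bounded solution of $Hu=Eu$. Then $u=-G_0Vu$, where $G_0=(H_0-E)^{-1}$ decays exponentially. It follows that $(1+G_0|_XV)u|_X$ decays faster than every power of $R_X$. For all but finitely many $X$, the inverse of $1+G_0|_XV$ has norm $O(R_X^{d+1})$. Thus $Vu$ decays rapidly and $u\in\ell^2$.

By Schnol's theorem, spectrally almost every $E$ admits a nonzero polynomially bounded solution. The spectrum outside the band is therefore pure point. ∎

## 10. Conclusions

Finite optical depth is not necessary for extended states in a sparse medium of strong scatterers. For $\alpha_d<\alpha<1$ the whole free band remains absolutely continuous, in every dimension $d\ge2$. The optical theorem compensates the quadratic variation of the Poisson flow, and this keeps the losses polynomial in the number of collisions.

The exponent $\alpha_d$ given by the proof is very close to $1$ and has not been optimized. The argument uses $\alpha<1$, so the critical value $\alpha=1$ is not covered. The range $0<\alpha\le\alpha_d$ is also not settled here.

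## Appendix

We prove Lemma 4.1. Replacing $\pi$ by $\pi_\infty$ changes the resolvent by $O(\eta^{-2}BL^{-\alpha})=O(r^{-1})$ in norm. It therefore suffices to study $M_\infty=(H_0+\zeta\pi_\infty-z)^{-1}$.

Fix $y$, and put
$$R=r+|y|,\qquad b=|\zeta|\pi_\infty(y),\qquad \omega(x)=1+b|x-y|,$$
$$z_y=z-\zeta\pi_\infty(y),\qquad G_y=(H_0-z_y)^{-1},\qquad W=\zeta(\pi_\infty-\pi_\infty(y)).$$
Then $\operatorname{Im}z_y\gtrsim b$, $b\lesssim r^{-1/2}$ and $bR\gtrsim R^\kappa$. Differentiating the symbol of $G_y$ gives, for integers $j\ge0$,
$$\|\omega^jG_y\omega^{-j}\|\lesssim_jb^{-1}. \tag{A.1}$$

Fix an integer $J$ with $\kappa J\ge K+2$. Let $W_J$ be the Taylor polynomial of $W$ at $y$ of degree $J-1$. For some $C=C(J,\kappa)$,
$$|W|+|W_J|\lesssim bR^{-\kappa}\omega^C,\qquad|W-W_J|\lesssim bR^{-\kappa J}\omega^C . \tag{A.2}$$
For $|x-y|\le R/2$ this is Taylor's formula. Elsewhere $\omega\gtrsim R^\kappa$, so powers of $\omega$ absorb all the powers of $R$.

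Expand
$$M_\infty\delta_y=\sum_{n<J}G_y(-WG_y)^n\delta_y+M_\infty(-WG_y)^J\delta_y .$$
By (A.1) and (A.2), the last term has norm $O(\eta^{-1}R^{-\kappa J})$. Replacing $W$ by $W_J$ in the other terms costs $O(b^{-1}R^{-\kappa J})$. Both errors are $O(r^{-1})$.

The function $W_J$ is $b$ times a polynomial in $b(x-y)$ with bounded coefficients. After translating $y$ to the origin, the Fourier transform of each term with $n\ge1$ is therefore a finite sum of expressions
$$c\,b^j\varphi(\xi)\,(e(\xi)-z_y)^{-j-1},\qquad j\ge1 .$$
Here $|c|\lesssim1$, and $\varphi$ belongs to a fixed finite family of trigonometric polynomials. By (3.1), the Fourier coefficients of each expression are $O(b^{1/7})$.

By the Hölder continuity in Lemma 3.1, the entries of $G_y-G_0$ are also $O(b^{1/7})$. The total error is $O(r^{-1/14})$, which is less than $\theta^2$. ∎
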